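\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\vare}{\varepsilon}

\title{Caterpillars, large cliques and near-linear stable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The polynomial Gy\'arf\'as--Sumner conjecture says that, for every forest $T$, graphs with no induced copy of $T$ have chromatic number at most polynomial in their clique number. We prove an approximate version for every caterpillar $T$: each such graph with $n$ vertices and clique number $\omega$ has chromatic number at most $n^{o(1)}+2^{(\log\omega)^{1+o(1)}}$. In particular, it has a stable set of size $n^{1-o(1)}$ or a clique of size $2^{(\log n)^{1-o(1)}}$.

Nguyen, Scott and Seymour found stable sets of size $n^{1-o(1)}$, for all forests, when $\omega$ is bounded. Our theorem shows that for caterpillars these persist until $\omega$ is almost a power of $n$. We do not obtain a polynomial bound.
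\end{abstract}

\section{Introduction}

All graphs are finite and simple, and $\log$ is the binary logarithm. We write $|G|$, $\chi(G)$, $\omega(G)$ and $\alpha(G)$ for the number of vertices, the chromatic number, the clique number and the stability number of $G$. A {\em copy} of $T$ in $G$ is an induced subgraph isomorphic to $T$, and $G$ is {\em $T$-free} if there is none.

Gy\'arf\'as~\cite{gyarfas} and Sumner~\cite{sumner} conjectured that for every forest $T$, the chromatic number of a $T$-free graph is bounded in terms of its clique number. Nguyen, Scott and Seymour~\cite{nss} proved the following approximation.

\begin{thm}\label{NSS}
If $T$ is a forest and $k$ is fixed, then $T$-free graphs $G$ with $\omega(G)\le k$ have stable sets of size $|G|^{1-o(1)}$.
\end{thm}

Bierbaumer and Buci\'c~\cite{bb} improved this to $\chi(G)\le C_{T,k}(\log|G|)^{14k}$. Both arguments lower the clique number by one at a time, and both bounds are trivial once $\omega(G)\ge \log|G|$.

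What happens when the clique number grows? Here the central question is the following stronger conjecture (see~\cite{p5} for its history).

\begin{thm}\label{polyGS}
{\bf Conjecture:} For every forest $T$ there exists $d$ such that $\chi(G)\le\omega(G)^d$ for all $T$-free graphs $G$.
\end{thm}

If \ref{polyGS} holds for $T$, then the conclusion of \ref{NSS} holds whenever $\omega(G)=|G|^{o(1)}$. Also $T$ then satisfies the Erd\H{o}s--Hajnal conjecture~\cite{eh}: every $T$-free graph has a clique or stable set of polynomial size.

Recent progress has centred on paths. Conjecture \ref{polyGS} was proved for the five-vertex path by Nguyen~\cite{p5}, and for the seven-vertex path by Huang and Zhou~\cite{p7}. A quasi-polynomial bound for all paths appears in~\cite{quasi}. The Erd\H{o}s--Hajnal conjecture for all paths was first proved up to an $o(1)$ in the exponent of $\log|G|$, by Nguyen, Scott and Seymour~\cite{density5}. It was then proved in full by Nguyen~\cite{ehpaths}, who also treats a family of subdivided claws, and by Huang, Zhou and Zhou~\cite{hzz}.

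A {\em caterpillar} is a tree with a path that contains all its vertices of degree at least two. It can have any number of vertices of large degree, and these can be adjacent. For a general caterpillar $T$, the best bound we know of in the literature for the largest clique or stable set in a $T$-free graph $G$ is $2^{c\sqrt{\log|G|\log\log|G|}}$, which is valid for every excluded graph~\cite{bnss}. We prove \ref{polyGS} for all caterpillars, up to two error terms.

\begin{thm}\label{main}
For every caterpillar $T$ and every $\vare>0$ there exists $C$ such that every non-null $T$-free graph $G$ satisfies
$$\chi(G)\le C|G|^{\vare}+2^{(\log\omega(G))^{1+\vare}}.$$
\end{thm}

This is a consequence of the next statement.

\begin{thm}\label{mainstable}
For every caterpillar $T$ and every $\vare>0$, every sufficiently large $T$-free graph $G$ has a stable set of size at least $|G|^{1-\vare}$ or a clique of size at least $2^{(\log|G|)^{1-\vare}}$.
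\end{thm}

So for caterpillars, \ref{NSS} remains true when $\omega(G)$ is as large as $2^{(\log|G|)^{0.99}}$, say. Theorem \ref{mainstable} also gives the ``near'' Erd\H{o}s--Hajnal property of~\cite{density5} for all caterpillars, but its stable set outcome is much stronger than that property asks for. An Erd\H{o}s--Hajnal theorem only promises a stable set of size $|G|^c$ for some small $c$, and so gives no bound on $\chi(G)$ better than $|G|^{1-c}$.

Both theorems extend to forests whose components are caterpillars, because such a forest is an induced subgraph of a caterpillar. They fall short of \ref{polyGS} by the term $|G|^\vare$ and by the $\vare$ in the exponent of $\log\omega(G)$, and we have not been able to remove either.

The proof is a bootstrapping argument. Suppose that \ref{mainstable} is known with a clique of size $2^{c(\log|G|)^\beta}$, and let $G$ have clique number at most $N$ and no near-linear stable set.
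\begin{itemize}
\item A sparse $T$-free graph breaks into small pieces with no edges between them, after we lose a factor polynomial in $N$ (section 2). So we can pass to a part of $G$ with no large sparse induced subgraph.
\item A random sample of size polynomial in $N$ from this part has no near-linear stable set. Hence it has a large clique, and this yields a very dense induced subgraph of $G$ (section 3).
\item Inside nested dense subgraphs we try to grow $T$. When we get stuck, we can divide the clique number by $2^{c'(\log N)^\beta}$, again at a cost polynomial in $N$ (section 4).
\end{itemize}
Repeating these steps replaces $\beta$ by $1/(2-\beta)$, and so we obtain the exponents $1/2,2/3,3/4,\ldots$ (section 5). Only the third step needs $T$ to be a caterpillar.

Several ingredients come from earlier work. Section 2 adapts the dense blocks and the two-level embedding of Bierbaumer and Buci\'c~\cite{bb}, together with the deletion scheme of~\cite{nss}. The sampling in section 3 follows Buci\'c, Fox and Pham~\cite{bfp}, and uses the method of Kleitman and Winston~\cite{kw}. Section 4 is a relative of Gy\'arf\'as's path argument, and of the arguments for dense path-free graphs in~\cite{density5,ehpaths,p7}.

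\section{Breaking up a sparse graph}

A {\em non-neighbour} of $v$ is a vertex different from $v$ and not adjacent to it. Two disjoint sets are {\em anticomplete} if no edge joins them. We write $N(v)$ for the set of neighbours of $v$, and $\alpha(X),\omega(X)$ for $\alpha(G[X]),\omega(G[X])$. We begin with two easy lemmas.

\begin{thm}\label{nonnbrs}
Let $\omega(G)\le N$, and let $R\subseteq V(G)$ with $|R|\ge4N$. Then at least half the vertices in $R$ have at least $|R|/(4N)$ non-neighbours in $R$.
\end{thm}
\Proof
Let $R_0$ be the set of the other vertices of $R$. Choosing greedily, we find a clique in $R_0$ of size at least $|R_0|/(|R|/(4N)+1)\ge 2N|R_0|/|R|$. So $|R_0|\le|R|/2$. This proves \ref{nonnbrs}.~\bbox

\begin{thm}\label{spot}
Let $T$ be a tree with $t$ vertices, and let $\delta,D>0$ with $\delta D\ge4t$. Let $G$ be a $T$-free graph with maximum degree at most $D$ and average degree at least $2\delta D$. Then some set of at most $2D$ vertices spans at least $\delta^2D^2/(32t^2)$ edges.
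\end{thm}
\Proof
By passing to an induced subgraph, we may assume that $G$ has minimum degree at least $\delta D$. Put $p=\delta D/(4t)$, and call two vertices {\em close} if they have more than $p$ common neighbours. Suppose that the result fails. Then for all vertices $v,z$, possibly equal, $N(v)\cup N(z)$ spans fewer than $p^2/2$ edges. Consequently fewer than $p$ neighbours of $v$ are close to $z$.

We build a copy of $T$ one leaf at a time, keeping no two of its vertices close. Let $U$ be the set chosen so far, and suppose that we need a new neighbour of $v\in U$. Among the neighbours of $v$, at most $t$ lie in $U$, at most $tp$ are adjacent to another member of $U$, and at most $tp$ are close to a member of $U$. Since $t+2tp<\delta D$, there is a suitable choice. So $G$ contains a copy of $T$, a contradiction. This proves \ref{spot}.~\bbox

In the main result of this section, the fraction of the graph that we keep does not depend on how small the pieces are.

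\begin{thm}\label{breakup}
For every tree $T$ there exists $a\ge1$ with the following property. Let $N\ge2$ be an integer, let $\Delta\ge1$, and let $G$ be a $T$-free graph with $\omega(G)\le N$, $|G|\le2^N$ and maximum degree at most $\Delta$. Then there are pairwise anticomplete subsets of $V(G)$, each of size at most $2\Delta$, whose union has size at least $|G|/N^a$.
\end{thm}
\Proof
Let $t=|T|$, and put
$$\delta=\frac1{32N},\qquad \eta=\frac{\delta^2}{32t^2},\qquad \kappa=\frac{4(4t+2)(4N)^t}{\eta},\qquad M=\lceil\kappa+(2\kappa+1)(N+1)^t\rceil.$$
Thus $1/\eta$, $\kappa$ and $M$ are at most $N^{O(1)}$. Here and below, the implicit constants depend only on $T$.

Start with $H=G$. While $H$ has maximum degree $D\ge1$ and fewer than $|G|/(4N)$ of its vertices have degree more than $D/2$, delete those vertices. Each step at least halves the maximum degree, so there are at most $N$ steps, and at the end $|H|\ge3|G|/4$. Let $D\le\Delta$ be the final maximum degree. If $D<4N\kappa$, then $H$ has a stable set of size $|G|/N^{O(1)}$, and its singletons satisfy the theorem. So we assume that $D\ge4N\kappa$. Then $\delta D\ge4t$, and $H$ has at least $D|G|/(16N)$ edges. Put
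$$\theta=D/\kappa\ge4N,\qquad d=\eta D/4=(4t+2)(4N)^t\theta.$$

Take a maximal family of disjoint subsets of $V(H)$, each with at most $2D$ vertices and spanning at least $\eta D^2$ edges. Its union has at least $|G|/(32N)$ vertices, since otherwise the rest of $H$ has average degree at least $2\delta D$, and \ref{spot} extends the family. Each member is joined by $\theta^2$ or more edges to at most $2\kappa^2$ others. So there is a subfamily with $q$ members, where
$$qD\ge\frac{|G|}{64N(2\kappa^2+1)},$$
such that every two are joined by fewer than $\theta^2$ edges. Call these members {\em blocks}.

Say that a vertex of $H$ is {\em heavy} on a block $B$ if it is not in $B$ and has at least $\theta$ neighbours in $B$. Each vertex is heavy on at most $\kappa$ blocks. At most $2\kappa D$ vertices are heavy on a given block, and each other block contains fewer than $\theta$ of them.
\\
\\
(1) {\em Let $W$ be a nonempty subset of the union of the blocks, such that each vertex in $W$ has at least $d$ neighbours in $W$ that lie in its own block. Then there are a block $B$ and sets $A\subseteq B\cap W\subseteq F\subseteq W$, with $|A|\ge\theta$ and $|F|\le8t\kappa D$, such that for each $v\in A$, fewer than $M$ blocks contain a neighbour of $v$ in $W\setminus F$.}
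\\
\\
Suppose not. Root $T$, and call its vertices even or odd according to their depth. We grow a copy of a subtree of $T$ containing the root, with vertex set $U\subseteq W$. A block is {\em used} if it meets $U$. We maintain the following:
\begin{itemize}
\item each embedded odd vertex has all its children embedded, and lies in the same block as its parent;
\item the embedded even vertices lie in distinct blocks, and no vertex of $U$ is heavy on a used block;
\item for each embedded even vertex $u$, with $j$ embedded children say, there is a set $R(u)\subseteq W\setminus U$ of at least $d/(4N)^j$ neighbours of $u$ in its block, anticomplete to those children.
\end{itemize}
To start, map the root to any vertex of $W$. If $T$ is not yet embedded, some embedded even vertex $u$ lacks a child. Let $B$ be its block. Let $A$ be the set of vertices in $R(u)$ that have at least $|R(u)|/(4N)$ non-neighbours in $R(u)$, have no neighbour in $U\setminus B$, and are not heavy on a used block. By \ref{nonnbrs},
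$$|A|\ge|R(u)|/2-2t\theta\ge\theta.$$
Let $F$ consist of the vertices in $W$ that have a neighbour in $U$, or lie in a used block, or are heavy on a used block, or lie in a block on which some member of $U$ is heavy. Then $|F|\le8t\kappa D$.

By our supposition, some $v\in A$ has $M$ neighbours in $W\setminus F$ that lie in distinct blocks. Discard those in blocks on which $v$ is heavy. Each remaining one is heavy on at most $\kappa$ blocks, so we can choose $(M-\kappa)/(2\kappa+1)\ge(N+1)^t$ of them such that none is heavy on the block of another. By Ramsey's theorem, $t$ of these are pairwise nonadjacent.

Use $v$ as the missing child of $u$, and use as many of these $t$ vertices as are needed for the children of $v$. Replace $R(u)$ by the set of non-neighbours of $v$ in it. For each new even vertex $w$, let $R(w)$ be the set of its neighbours in $W$ that lie in its block. The enlarged subtree is induced, and the three conditions still hold. So eventually we obtain a copy of $T$, a contradiction. This proves (1).

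\bigskip
Now let $W$ be the union of the blocks, and repeat the following until $W$ is empty. If some vertex in $W$ has fewer than $d$ neighbours in $W$ in its own block, delete it. Otherwise apply (1), record the set $A$, and delete $F$. Let $A_1,\ldots,A_r$ be the recorded sets, in order; they are disjoint.

Initially at least $q\eta D^2$ edges lie inside blocks. Deletions of the first kind remove at most $2qDd=q\eta D^2/2$ of them in total, and each deletion of the second kind removes at most $8t\kappa D^2$. So $r\ge q\eta/(16t\kappa)$, and
$$|A_1\cup\cdots\cup A_r|\ge r\theta\ge\frac{\eta\,qD}{16t\kappa^2}\ge\frac{|G|}{N^{O(1)}}.$$

For $v\in A_i$, fewer than $M$ blocks contain a neighbour of $v$ in $A_{i+1}\cup\cdots\cup A_r$, and the block of $v$ is not one of them. Select each block independently with probability $1/(2M)$. Keep $v$ if its block is selected and none of those other blocks is. This has probability at least $1/(4M)$, so for some outcome we keep at least $|G|/N^{O(1)}$ vertices. Kept vertices in different blocks are nonadjacent, and blocks have size at most $2\Delta$. This proves \ref{breakup}.~\bbox

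\section{Sampling}

In this section, fix a tree $T$ and $0<\vare<1$. Constants, and the meaning of ``sufficiently large'', may depend on both. For an integer $N\ge2$, an {\em $N$-graph} is a $T$-free graph $G$ with $\omega(G)\le N$ and $|G|\le2^N$. For nonempty $X\subseteq V(G)$, define
$$\phi(X)=|X|^{1-\vare}/\alpha(X).$$
This measures how far $X$ is from having a near-linear stable set. We use two properties without comment: $|X|\ge\phi(X)$, and $\phi(Y)\ge\phi(X)|Y|/|X|$ for nonempty $Y\subseteq X$.

Call $X$ {\em critical} if $\phi(Y)\le\phi(X)$ for every nonempty $Y\subseteq X$. Every nonempty set has a critical subset on which $\phi$ is at least as large. This subset may be tiny, and that is why we keep track of $\phi$ and not of size. Critical sets have no large sparse subsets.

\begin{thm}\label{critical}
There is an integer $b\ge2/\vare$ with the following property. Let $X$ be a critical set in an $N$-graph, with $|X|\ge N^b$, and let $Y\subseteq X$ with $|Y|\ge N^{-b\vare/2}|X|$. Then some vertex of $Y$ has more than $N^{-b}|X|$ neighbours in $Y$.
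\end{thm}
\Proof
Let $a$ be as in \ref{breakup}, and choose an integer $b>2(a+1)/\vare$. Suppose that $G[Y]$ has maximum degree at most $N^{-b}|X|$. By \ref{breakup} there are pairwise anticomplete nonempty sets $Y_i\subseteq Y$, each of size at most $2N^{-b}|X|$, with total size at least $|Y|/N^a$. Since $X$ is critical,
$$\alpha(X)\ge\sum_i\alpha(Y_i)\ge\alpha(X)\sum_i\left(\frac{|Y_i|}{|X|}\right)^{1-\vare}\ge\alpha(X)\,\frac{|Y|}{N^a|X|}\,(2N^{-b})^{-\vare}.$$
So $|Y|/|X|\le N^{a+1-b\vare}<N^{-b\vare/2}$, a contradiction. This proves \ref{critical}.~\bbox

To start the bootstrapping we need a theorem of Scott, Seymour and Spirkl~\cite{sss}.

\begin{thm}\label{SSS}
For every tree $T$ there is an integer $h\ge 1$ such that, for all $s\ge2$, every $T$-free graph with no $K_{s,s}$ subgraph has average degree at most $s^h$.
\end{thm}

It lets us halve the clique number at polynomial cost.

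\begin{thm}\label{halve}
There exists $a$ such that the following holds for all sufficiently large $N$. In an $N$-graph, every set $X$ with $\phi(X)\ge N^a$ has a subset $Y$ with $\phi(Y)\ge\phi(X)/N^a$ and $\omega(Y)\le\omega(X)/2$.
\end{thm}
\Proof
Let $b,h$ be as in \ref{critical} and \ref{SSS}, and put
$$x=N^{-b},\quad s=N^2,\quad m=N^{b+2h+4},\quad\gamma=m^{-8},\quad a=8(b+2h+4)+1.$$
We may assume that $X$ is critical. Let $n=|X|\ge m$.
\\
\\
(1) {\em There are $A,B\subseteq X$, both of size at least $\gamma n$, such that each vertex in $A$ is adjacent to all but at most $|B|/(2N)$ vertices in $B$.}
\\
\\
By \ref{critical}, at least half the vertices in $X$ have more than $xn$ neighbours in $X$. So at least a fraction $x/2$ of the pairs in $X$ are edges. Let $S$ be a uniformly random $m$-subset of $X$. With probability at least $x/4$, at least a fraction $x/4$ of the pairs in $S$ are edges. In that case $G[S]$ has average degree more than $s^h$, and so contains $K_{s,s}$ by \ref{SSS}.

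Suppose that (1) fails. We count the sequences $u_1,\ldots,u_s,v_1,\ldots,v_s$ of distinct vertices in $X$ with every $u_i$ adjacent to every $v_j$. Let $B_0=X$, and let $B_i$ be the set of common neighbours of $u_1,\ldots,u_i$ in $X$. At most $\gamma^sn^{2s}$ sequences have $|B_s|<\gamma n$.

For any other sequence, at most $2N\ln(1/\gamma)\le s/2$ indices $i$ satisfy $|B_i|<(1-1/(2N))|B_{i-1}|$. For each remaining index, the failure of (1) puts $u_i$ in a set of size less than $\gamma n$ determined by $B_{i-1}$. So there are at most $2^s\gamma^{s/2}n^{2s}$ such sequences. Hence $G[S]$ contains $K_{s,s}$ with probability at most
$$(\gamma^s+2^s\gamma^{s/2})m^{2s}\le2^{s+1}m^{-2s}<x/4,$$
a contradiction. This proves (1).

\bigskip
Let $K$ be a largest clique in $A$, and let $B'$ be the set of its common neighbours in $B$. Then $|B'|\ge|B|/2$ and $\omega(A)+\omega(B')\le\omega(X)$. Both $A$ and $B'$ have size at least $n/N^a$, so one of them satisfies the theorem. This proves \ref{halve}.~\bbox

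For the later rounds we need a standard consequence of the Kleitman--Winston method.

\begin{thm}\label{KW}
Let $G$ be a graph with $n$ vertices, let $m$ be an integer with $2\le m\le n$, and let $0<x\le1$ and $1/m\le\gamma<1$. Suppose that every induced subgraph $H$ with $|H|\ge\gamma n$ has a vertex of degree at least $x|H|$. Then, with probability at least $7/8$, a uniformly random $m$-subset $S$ of $V(G)$ satisfies
$$\alpha(S)\le6\gamma m+9x^{-1}(\log m)^2.$$
\end{thm}
\Proof
Fix an ordering of $V(G)$. Given a stable set $I$, start with $P=\emptyset$ and $C=V(G)$. While $|C|\ge\gamma n$, take the first vertex $v$ of maximum degree in $G[C]$ and delete it from $C$; if $v\in I$, also add $v$ to $P$ and delete its neighbours from $C$. At the end, $P\subseteq I\subseteq P\cup C$ and $|C|<\gamma n$, and $C$ is determined by $P$. Each addition to $P$ multiplies $|C|$ by at most $1-x$, so $|P|\le q$, where $q=\lfloor x^{-1}\ln(1/\gamma)\rfloor+1\le2x^{-1}\log m$.

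Let $r=\lceil6\gamma m+q\log m+4\rceil$. If $\alpha(S)\ge q+r$, then $S$ contains some such set $P$ and $r$ vertices of the corresponding set $C$. This has probability at most
$$\sum_{j\le q}n^j\left(\frac{e\gamma n}{r}\right)^r\left(\frac mn\right)^{j+r}\le2m^q2^{-r}\le\frac18.$$
Since $q+r\le6\gamma m+9x^{-1}(\log m)^2$, this proves \ref{KW}.~\bbox

Say that $\beta\in(0,1)$ is {\em attainable} for $T$ if for every $\vare'>0$ there exists $c>0$ such that every sufficiently large $T$-free graph $G$ satisfies
$$\alpha(G)\ge|G|^{1-\vare'}\qquad\text{or}\qquad\log\omega(G)\ge c(\log|G|)^\beta.$$
A nonempty set $Y$ is {\em $y$-dense} if each of its vertices has fewer than $y|Y|$ non-neighbours in $Y$.

\begin{thm}\label{dense}
Let $\beta$ be attainable for $T$. Then there exist $a\ge1$ and $c>0$ such that the following holds for all sufficiently large $N$, with $y=2^{-c(\log N)^\beta}$. In an $N$-graph, every set $X$ with $\phi(X)\ge N^a$ has a $y$-dense subset $Y$ with $\phi(Y)\ge\phi(X)/N^a$.
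\end{thm}
\Proof
Let $b$ be as in \ref{critical}, and put $a=2b$ and $m=N^a$. Let $2c$ be the constant in the definition of attainability for $\vare'=\vare/5$. We may assume that $X$ is critical. Suppose that no subset of $X$ of size at least $|X|/m$ is $y$-dense.

By \ref{critical}, we can apply \ref{KW} to $G[X]$ with $x=m^{-1/2}$ and $\gamma=m^{-\vare/4}$. We can also apply it to the complement of $G[X]$, with $x=y$ and $\gamma=1/m$. So some $m$-subset $S$ of $X$ satisfies both
\begin{align*}
\alpha(S)&\le6m^{1-\vare/4}+9m^{1/2}(\log m)^2<m^{1-\vare/5},\\
\omega(S)&\le6+9y^{-1}(\log m)^2<y^{-2}\le2^{2c(\log m)^\beta},
\end{align*}
as $N$ is sufficiently large. Since $G[S]$ is $T$-free, this contradicts the choice of $c$. This proves \ref{dense}.~\bbox

\section{Growing a caterpillar}

Fix $t\ge1$. For $j\ge0$, let $T_j$ be obtained from a path with $j$ vertices in order $p_1,\ldots,p_j$ by attaching $t$ new leaves to each of them. We call $p_j$ its {\em tip}; $T_0$ is the null graph. Every caterpillar is an induced subgraph of $T_t$ for some $t$. We keep the function $\phi$ of the previous section.

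A $y$-dense set need not have a large subset with much smaller clique number, because a small proportion of non-edges can stop large cliques in different parts of the set from combining. We will use those non-edges to build the caterpillar. A vertex $u$ with some, but few, non-neighbours in a dense set becomes the new tip. The next tip will be one of its neighbours, and everything after that will be found among its non-neighbours. If this cannot be continued, we find sets whose cliques do combine.

\begin{thm}\label{grow}
Let $N\ge2$ be an integer, let $a\ge1$, and let $1/N\le\lambda\le1/(6t)$. Put
$$\ell=\lfloor1/(6\lambda)\rfloor,\qquad g=a+3t+3,\qquad a'=(t+2)g.$$
Let $G$ be a $T_t$-free graph with $\omega(G)\le N$, in which every set $X$ with $\phi(X)\ge N^a$ has a $\lambda^2$-dense subset $Y$ with $\phi(Y)\ge\phi(X)/N^a$. Then every set $X$ with $\phi(X)\ge N^{a'}$ has a subset $Y$ with $\phi(Y)\ge\phi(X)/N^{a'}$ and $\omega(Y)\le\omega(X)/\ell$.
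\end{thm}
\Proof
Let $f=\phi(X)\ge N^{a'}$, and suppose that $X$ has no such subset.

For $B\subseteq R\subseteq V(G)$ and $j\ge1$, call $B$ a {\em $j$-shadow in $R$} if there is a copy of $T_j$ disjoint from $R$, whose tip has set of neighbours in $R$ exactly $R\setminus B$, and whose other vertices have no neighbours in $R$. Every subset of $R$ counts as a $0$-shadow in $R$. Say that a $\lambda^2$-dense set $Y$ is {\em $j$-split} if every $R\subseteq Y$ with $|R|\ge|Y|/2$ contains a $j$-shadow $B$ with
$$|R|/(2N)\le|B|\le\lambda|Y|.$$

There is a $\lambda^2$-dense set $Y\subseteq X$ with $\phi(Y)\ge f/N^g$. It is $0$-split, because $|Y|\ge2N$ and so $\lceil|R|/(2N)\rceil\le|Y|/N\le\lambda|Y|$ for all $R\subseteq Y$. On the other hand no set is $t$-split, since $G$ is $T_t$-free. Choose $j<t$ maximum such that there is a $j$-split set $Y\subseteq X$ with $\phi(Y)\ge f/N^{(j+1)g}$, and fix such a set $Y$.
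\\
\\
(1) {\em Every $R\subseteq Y$ with $|R|\ge|Y|/2$ has disjoint subsets $Z,R'$ such that $\phi(Z)\ge f/(2N^{(j+2)g})$, $|R'|\ge|R|-3\lambda|Y|$, and each vertex in $R'$ has at most $|Z|/(2N)$ non-neighbours in $Z$.}
\\
\\
Let $B$ be a $j$-shadow in $R$ as above, and let $U$ be the vertex set of the corresponding copy of $T_j$. Apply \ref{nonnbrs} $t$ times, starting with $B$ and each time passing to the non-neighbours of the chosen vertex. We obtain a stable set $L\subseteq B$ of size $t$ and a set $B_1\subseteq B\setminus L$ anticomplete to $L$, with
$$|B_1|\ge|Y|/(4N)^{t+1}\ge|Y|/N^{3t+3}.$$
This is legitimate, because every set involved has size at least $\phi(Y)/N^{3t+3}\ge N^{g}\ge4N$. Also $\phi(B_1)\ge f/N^{(j+2)g-a}\ge N^a$. So there is a $\lambda^2$-dense set $Y'\subseteq B_1$ with $\phi(Y')\ge f/N^{(j+2)g}$.

By the choice of $j$, the set $Y'$ is not $(j+1)$-split. Thus there exists $Z\subseteq Y'$ with $|Z|\ge|Y'|/2$, such that every $(j+1)$-shadow in $Z$ of size at most $\lambda|Y'|$ has size less than $|Z|/(2N)$.

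Let $R'$ be the set of vertices in $R\setminus B$ that are adjacent to every vertex in $L$ and have at most $\lambda|Y'|$ non-neighbours in $Y'$. Since $Y$ is $\lambda^2$-dense, at most $t\lambda^2|Y|$ vertices of $Y$ have a non-neighbour in $L$. By double counting, at most $\lambda|Y|$ vertices of $Y$ have more than $\lambda|Y'|$ non-neighbours in $Y'$. As $|B|\le\lambda|Y|$, it follows that $|R'|\ge|R|-3\lambda|Y|$.

Let $u\in R'$. The set $U$ is anticomplete to $B$. If $j\ge1$, the only neighbour of $u$ in $U$ is the tip. Hence $U\cup\{u\}\cup L$ induces a copy of $T_{j+1}$ with tip $u$. This copy is disjoint from $Z$, and $U\cup L$ is anticomplete to $Z$. So the non-neighbours of $u$ in $Z$ form a $(j+1)$-shadow in $Z$, of size at most $\lambda|Y'|$. Therefore there are fewer than $|Z|/(2N)$ of them. This proves (1).

\bigskip
Let $R_0=Y$. For $i=1,\ldots,\ell$, apply (1) to $R_{i-1}$, and call the resulting sets $Z_i,R_i$. This is possible because $3\lambda\ell\le1/2$.

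We construct a clique by visiting $Z_\ell,\ldots,Z_1$ in that order. On reaching $Z_i$, the clique $K$ chosen so far lies in $R_i$ and has at most $N$ vertices. So the set $Z_i'$ of vertices in $Z_i$ adjacent to all of $K$ has size at least $|Z_i|/2$, and
$$\phi(Z_i')\ge f/(4N^{(t+1)g})\ge f/N^{a'}.$$
By our supposition, $Z_i'$ contains a clique of size more than $\omega(X)/\ell$; add it to $K$. At the end $K\subseteq X$ and $|K|>\omega(X)$, a contradiction. This proves \ref{grow}.~\bbox

\section{Improving the exponent}

It remains to iterate the reductions of the clique number.

\begin{thm}\label{iterate}
Let $T$ be a tree and let $0\le\beta<1$. Suppose that for every $\vare\in(0,1)$ there exist $a,c>0$ such that, for all sufficiently large $N$ and in every $N$-graph, each set $X$ with $\phi(X)\ge N^a$ has a subset $Y$ with
$$\phi(Y)\ge\phi(X)/N^a\qquad\text{and}\qquad\omega(Y)\le2^{-c(\log N)^\beta}\omega(X).$$
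Then $1/(2-\beta)$ is attainable for $T$.
\end{thm}
\Proof
Let $0<\vare<1/2$, and let $a,c$ be as in the hypothesis. Choose $c'>0$ with $a(1+1/c)(c')^{2-\beta}\le\vare$. Let $G$ be a $T$-free graph with $n$ vertices, where $n$ is sufficiently large, and with $\alpha(G)<n^{1-2\vare}$. Thus $\phi(V(G))>n^\vare$. Put
$$N=\left\lfloor2^{c'(\log n)^{1/(2-\beta)}}\right\rfloor.$$
It is enough to show that $\omega(G)>N$, so suppose not. Since $n$ is sufficiently large, so is $N$, and $n\le2^N$. Hence $G$ is an $N$-graph.

Let $r=\lfloor(\log N)^{1-\beta}/c\rfloor+1$. Then
$$ar\log N\le a(1+1/c)(\log N)^{2-\beta}\le\vare\log n,$$
and so $\phi(V(G))\ge N^{ar}$. We can therefore apply the hypothesis $r$ times in succession, starting with $V(G)$. We obtain a nonempty set with clique number at most $2^{-cr(\log N)^\beta}N<1$, which is impossible. This proves \ref{iterate}.~\bbox

Now we can prove \ref{mainstable}, in the following form.

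\begin{thm}\label{attain}
For every caterpillar $T$ and every integer $k\ge1$, the number $k/(k+1)$ is attainable for $T$. Consequently, for every $\vare>0$, every sufficiently large $T$-free graph $G$ satisfies $\alpha(G)\ge|G|^{1-\vare}$ or $\log\omega(G)\ge(\log|G|)^{1-\vare}$.
\end{thm}
\Proof
We may assume that $T=T_t$ for some $t$. By \ref{halve}, the hypothesis of \ref{iterate} holds with $\beta=0$ and $c=1$. So $1/2$ is attainable.

Suppose that $\beta=k/(k+1)$ is attainable. Given $\vare\in(0,1)$, let $a,c$ and $y=2^{-c(\log N)^\beta}$ be as in \ref{dense}, and put $\lambda=\sqrt y$. Since $0<\beta<1$, for all sufficiently large $N$ we have
$$1/N\le\lambda\le1/(6t)\qquad\text{and}\qquad\lfloor1/(6\lambda)\rfloor\ge2^{(c/3)(\log N)^\beta}.$$
By \ref{grow}, the hypothesis of \ref{iterate} holds for $\beta$, with constants $(t+2)(a+3t+3)$ and $c/3$. So $1/(2-\beta)=(k+1)/(k+2)$ is attainable, and the first statement follows by induction. For the second, choose $k$ with $k/(k+1)>1-\vare$. This proves \ref{attain}.~\bbox

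\noindent{\bf Proof of \ref{main}.}\ \ We may assume that $\vare\le1$ and that $\omega(G)\ge2$. Let $\delta=\vare/2$, so that $1/(1-\delta)\le1+\vare$. Choose $n_0$ such that \ref{mainstable}, with $\delta$ in place of $\vare$, applies to all graphs with more than $n_0$ vertices. Put $m=n_0+2^{(\log\omega(G))^{1+\vare}}$.

If $H$ is an induced subgraph of $G$ with $|H|>m$, then $(\log|H|)^{1-\delta}>\log\omega(G)$, and so $\alpha(H)\ge|H|^{1-\delta}\ge|H|/|G|^\delta$. Remove largest stable sets from $G$ one after another. After at most $|G|^\delta\ln|G|+1$ steps, at most $m$ vertices remain. Hence $\chi(G)\le|G|^\delta\ln|G|+1+m$, and this is at most $C|G|^\vare+2^{(\log\omega(G))^{1+\vare}}$ for a suitable $C$. This proves \ref{main}.~\bbox

Each round of the bootstrapping worsens the constants by a factor depending on $T$ and $\vare$, and this is why we do not reach the exponent $1$. By \ref{grow}, a clique of polynomial size in \ref{mainstable} would follow if one could take $y=N^{-c}$ in \ref{dense}.

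\end{document}
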